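\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\allowdisplaybreaks \numberwithin{equation}{section}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\centerline{\Large\bf Non-uniqueness for the 2D Boussinesq equations}
\smallskip
\centerline{\Large\bf in the whole supercritical range of dissipation}

\bigskip
\centerline{Claude. Autonomous unpublished manuscript}

\bigskip
{\bf Abstract:}~~%
We study the unforced two-dimensional Boussinesq equations on the torus with dissipation $\Lambda^{\alpha}u$ and $\Lambda^{\beta}\theta$, where $0<\alpha,\beta<1$. We prove that the Cauchy problem is ill-posed at every supercritical pair $\alpha+\beta<1$. A fluid at rest, with a suitable H\"older continuous temperature, has uncountably many global evolutions, all smooth for $t>0$ and all satisfying the energy equalities. The temperature lies in $C^{\gamma}$ for every $\gamma<1-\alpha-\beta$, and this exponent is optimal. In particular, for bounded temperatures, uniqueness in the natural class holds above the line $\alpha+\beta=1$ and fails below it.

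\vskip 1mm
{\bf AMS Subject Classification 2020:}\quad 35Q35; 35A02; 76D03; 76E05.

\vskip .3in
\section{Introduction}

This paper concerns the two-dimensional (2D) Boussinesq system
\begin{equation}\label{Bouss}
\left\{\aligned
&\partial_{t}u+(u\cdot\nabla)u+\Lambda^{\alpha}u+\nabla p=\theta e_{2},\\
&\partial_{t}\theta+(u\cdot\nabla)\theta+\Lambda^{\beta}\theta=0,\\
&\nabla\cdot u=0,\qquad (u,\theta)|_{t=0}=(u_{0},\theta_{0}),
\endaligned\right.
\end{equation}
on $\TT^{2}=(\mathbb{R}/2\pi\ZZ)^{2}$. Here $u$ is the velocity, $\theta$ the temperature, $p$ the pressure, $e_2=(0,1)$ and $\Lambda=(-\Delta)^{1/2}$. The system describes flow driven by buoyancy. The basic question about it is how much dissipation is needed to make it well-posed.

We first recall what is known for smooth data in the plane. One full Laplacian gives global regularity, by Chae \cite{C1} and Hou and Li \cite{HL}. Hmidi, Keraani and Rousset \cite{HK3,HK4} reached the exponents $(\alpha,\beta)=(1,0)$ and $(0,1)$. Following Jiu, Miao, Wu and Zhang \cite{JMWZ}, a pair $(\alpha,\beta)$ is called subcritical, critical or supercritical when $\alpha+\beta$ is larger than, equal to or smaller than $1$. In the subcritical range, after \cite{MX,CV,YJW}, Ye and Xu \cite{YX} proved global regularity for
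$$\beta>\max\Big\{\frac23,\frac{4-\alpha^{2}}{4+3\alpha}\Big\}\ \ \Big(\alpha\le\frac23\Big),\qquad \beta>\frac{2-\alpha}{2}\ \ \Big(\alpha\geq\frac23\Big),$$
and named $\alpha+\beta>1$ as the expected condition. Stefanov, Wu, Xu and Ye obtained that condition for $\alpha>\frac23$ in \cite{SWXY} and enlarged the range for $\alpha\le\frac23$ in \cite{SWXY2}. On the critical line, the results of \cite{JMWZ,SW,WXXY} were recently extended to $\alpha>\frac{\sqrt{57}-5}{4}$ by Li, Wu, Xu and Ye \cite{LWXY}.

Much less is known below the line. Eventual regularity holds in part of that region \cite{JWY,WXXY}. Finite-time singularities have been found for the system without dissipation, with a boundary \cite{CH} or with a force \cite{CLM}. Norm inflation in supercritical spaces is studied in \cite{CX}. These results leave open whether the line $\alpha+\beta=1$ marks a change in the behaviour of the unforced equations \eqref{Bouss}, or only a limit of the available estimates.

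We show that it marks a change, along its whole length. Put $m=\max\{\alpha,\beta\}$. For $0\le\gamma<1-m$ let $X^{\gamma}$ be the class of pairs with
$$\theta\in L^{\infty}(0,T;C^{\gamma}),\qquad u\in L^{\infty}(0,T;C^{\gamma+m}),$$
where $C^{0}$ means $L^{\infty}$. This is the regularity that the linear part of \eqref{Bouss} produces from $u_0=0$ and $\theta_{0}\in C^{\gamma}$. Our main result is the following.

\begin{thm}\label{Th1}
Let $\alpha,\beta>0$ and $\alpha+\beta<1$. There is a temperature $\theta_{0}$, lying in $C^{\gamma}(\TT^{2})$ for all $\gamma<1-\alpha-\beta$, such that \eqref{Bouss} with $u_{0}=0$ has uncountably many global solutions. Each of them is smooth on $\TT^{2}\times(0,\infty)$, belongs to $X^{\gamma}$ for all $\gamma<1-\alpha-\beta$, and satisfies for all $t\geq0$
\begin{align*}
\|\theta(t)\|_{L^2}^{2}+2\int_{0}^{t}\|\Lambda^{\frac\beta2}\theta\|_{L^2}^{2}\,dt'&=\|\theta_{0}\|_{L^2}^{2},\\
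\|u(t)\|_{L^2}^{2}+2\int_{0}^{t}\|\Lambda^{\frac\alpha2}u\|_{L^2}^{2}\,dt'&=2\int_{0}^{t}\!\!\int\theta u_{2}\,dx\,dt'.
\end{align*}
For any given $\gamma<1-\alpha-\beta$, the norm $\|\theta_{0}\|_{C^{\gamma}}$ can be taken arbitrarily small.
\end{thm}

A standard argument shows that the exponent cannot be improved.

\begin{thm}\label{Th2}
Let $0<\alpha,\beta<1$, $0\le\gamma<1-m$ and $\gamma>1-\alpha-\beta$. Then two weak solutions of \eqref{Bouss} in $X^{\gamma}$ with the same initial data coincide.
\end{thm}

\begin{rem}\rm
The case $\gamma=0$ corresponds to the maximum principle for $\theta$. In $X^{0}$, uniqueness holds if $\alpha+\beta>1$ and fails if $\alpha+\beta<1$. The failure includes the region $\beta>\frac12$, where thermal diffusion is faster than free fall at small scales. As far as we know, Theorem \ref{Th1} is the first non-uniqueness result of this kind for \eqref{Bouss}: there is no force, the fluid starts at rest, and the solutions are Leray--Hopf solutions.
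\end{rem}

\begin{rem}\rm
The proof also gives two sequences of smooth data which converge to $(0,\theta_{0})$ in $C^{\gamma+m}\times C^{\gamma}$, while their smooth solutions stay apart in $L^{2}$. So when $\alpha+\beta<1$, smooth solutions obey no stability estimate in terms of these norms.
\end{rem}

\begin{rem}\rm
We do not decide whether smooth data can blow up when $\alpha+\beta\le1$, and we do not treat the endpoint $\gamma=1-\alpha-\beta$. Our data depend on one variable, which is why we work on the torus.
\end{rem}

Let us describe the proof. We start from an exact solution made of parallel layers with frequencies $N_{1}\ll N_{2}\ll\cdots$. Layer $n$ is unstable for a short time and is then erased by dissipation. During its life it amplifies a suitable disturbance by a large power of $N_{n}$. The disturbance dies with the layer, but its quadratic flux leaves a low-frequency imprint. We arrange that this imprint is the disturbance which layer $n-1$ amplifies. Starting from $n=\infty$, a nonzero disturbance then grows out of zero initial data. The instability depends on which dissipation is stronger:
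\begin{align*}
&\mbox{\textbf{Case 1}}:\ \alpha<\beta,\quad\mbox{vertical layers and the instability of the shear they create};\\
&\mbox{\textbf{Case 2}}:\ \alpha\geq\beta,\quad\mbox{horizontal layers and the Rayleigh--Taylor instability}.
\end{align*}
Two facts are needed in each case. One is a bound for the growth of all disturbances, with an arbitrarily small loss in the exponent (Lemma \ref{growth}). The other is that the imprint does not vanish (Lemma \ref{imprint}).

Several ideas come from earlier work. Instability was linked to non-uniqueness by Jia and \v{S}ver\'ak \cite{JS} and, for forced equations, in \cite{Vishik,ABC,AC}. Those works use an unstable self-similar mode. The closest antecedents of our scheme are due to Palasek \cite{Pal} and Coiculescu and Palasek \cite{CP}, who pass from each frequency of lacunary data to the next lower one by a quadratic interaction. Here that transfer acts on a tiny disturbance and is compensated by instability, which is what allows H\"older continuous data. Prescribing a flux through the square root of an amplitude comes from convex integration \cite{DS}. The use of a nearly dominant growing mode goes back to \cite{GS,Grenier}.

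Section 2 contains the estimates for a single layer. Theorems \ref{Th1} and \ref{Th2} are proved in Sections 3 and 4. The Appendix proves the spectral lemma used in Case 1.

\vskip .3in
\section{A priori estimates}

In Sections 2 and 3 we assume $\alpha+\beta<1$. Solutions have zero mean, the measure is normalized, $\|\cdot\|$ is the $L^{2}$ norm, and Sobolev norms are homogeneous. We put $(x,y)=(x_{1},x_{2})$ in Case 1 and $(x,y)=(x_{2},x_{1})$ in Case 2. The dual variable is $\xi=(l,k)$, and $u=(u^{x},u^{y})$.

\medskip\noindent\textbf{Parameters.}
Let $\mu=\min\{\alpha,\beta\}$. Let $c=\frac12\min\{\alpha,\beta-\alpha\}$ in Case 1 and $c=\frac\beta2$ in Case 2, and let $\eta=c\mu/100$. The letter $C$ denotes numbers depending only on $\alpha,\beta$. Fix an integer $P\geq10$, much larger than the finitely many exponents $C$ that occur below, and an integer $q\geq10P/\eta$. A growth constant $\lambda=\lambda(\alpha,\beta)>0$ will be defined in each case. Put
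$$M_{*}=2Pq/\lambda,\qquad \varepsilon=\eta/(10M_{*}).$$
Lemmas \ref{flux1} and \ref{flux2} then select rational numbers $\kappa>0$ and $b$ with $2b\notin\ZZ$, and an even trigonometric polynomial $\mathsf p(X)$ with frequencies in $\pm(b+\ZZ)$. Finally, $N_{1}$ is a sufficiently large multiple of the denominators of $\kappa$ and $b$, and
$$N_{n+1}=N_{n}^{q},\qquad M_{n}=M_{*}\log N_{n},\qquad t_{n}=N_{n+1}^{-\eta}.$$
The positive constants $C'$ and $c'$ may depend on every parameter except $N_{1}$ and $n$.

\medskip\noindent\textbf{The layered solution.}
In Case 1 let $\bar u=v(x,t)e_{2}$, where
\begin{equation}\label{base1}
\begin{aligned}
v&=\sum_{n}M_{n}N_{n}^{\alpha-1}\big(e^{-N_{n}^{\alpha}t}-e^{-N_{n}^{\beta}t}\big)\cos N_{n}x,\\
\bar\theta&=\sum_{n}M_{n}N_{n}^{\alpha-1}\big(N_{n}^{\beta}-N_{n}^{\alpha}\big)e^{-N_{n}^{\beta}t}\cos N_{n}x.
\end{aligned}
\end{equation}
In Case 2 let $\bar u=0$ and
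\begin{equation}\label{base2}
\bar\theta=-\sum_{n}\Theta_{n}N_{n}^{\alpha+\beta-1}e^{-N_{n}^{\beta}t}\sin N_{n}x,\qquad
\Theta_{n}=\begin{cases}M_{n},&\alpha>\beta,\\ M_{n}^{2}/4,&\alpha=\beta.\end{cases}
\end{equation}
These are exact solutions of \eqref{Bouss} with $\bar u(0)=0$, and they belong to $X^{\gamma}$ for all $\gamma<1-\alpha-\beta$. A disturbance $w=(u,\theta)$ of $(\bar u,\bar\theta)$ satisfies
\begin{equation}\label{pert}
\partial_{t}w=\cA(t)w+\cN(w,w),\qquad \cN(w,\tilde w)=-\big(\PP(u\cdot\nabla\tilde u),\,u\cdot\nabla\tilde\theta\big).
\end{equation}
Here $\PP$ is the Leray projection and $\cA$ is the linearized operator. Its propagator $S(t,s)$ acts on each frequency $k$ separately.

\medskip\noindent\textbf{One layer.}
For the rest of this section fix $n$, and write
$$N=N_{n},\quad M=M_{n},\quad\tau=N^{-\mu},\quad I=[t_{n},t_{n-1}],\quad t_{*}=\tau(\log N)^{2}\in I.$$
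The notations $A\lesssim B$ and $A=O(B)$ mean $|A|\le C'(\log N)^{C'}B$. In particular $M\lesssim1$. A quantity is \emph{negligible} if it is $O(N^{-j})$ for every $j$. Let $v^{r}$ and $\theta^{r}$ be the sums in \eqref{base1}--\eqref{base2} with the $n$-th term removed. On $I$ the higher layers have already decayed, so
\begin{equation}\label{rest}
\sum_{l}|l|^{20}\big(|\widehat{v^{r}}(l)|+|\widehat{\theta^{r}}(l)|\big)\le N^{\eta/2},\qquad |I|\le N^{-\eta}.
\end{equation}
Layer $n$ is negligible for $t\geq t_{*}$. Its strength is measured by
$$\rho(t)=\frac M\tau e^{-t/\tau}\quad(\alpha\ne\beta),\qquad \rho(t)=\frac M{2\tau}e^{-t/2\tau}\quad(\alpha=\beta).$$
We set
$$g(t)=\exp\Big((\lambda+\varepsilon)\int_{0}^{t}\rho\Big),\qquad G=g(\infty)=N^{2Pq+\eta/10},$$
and
$$\|w\|_{*}=\begin{cases}
N^{-1}\|\curl u\|+N^{-1-\beta}\|\nabla\theta\|,&\alpha<\beta,\\
\|\theta\|+N^{\alpha/2}\|\Lambda^{\alpha/2}u\|,&\alpha>\beta,\\
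\|\theta\|+N^{\alpha}\|u\|,&\alpha=\beta.
\end{cases}$$

\begin{lemma}\label{growth}
There is $\delta\in(0,\kappa/2]$, independent of $N$, such that the following hold for $s\le t$ in $I$.

{\rm(a)} $\|S(t,s)w\|_{H^{j}}\le N^{C}\dfrac{g(t)}{g(s)}\|w\|_{H^{j}}$ for $1\le j\le5$.

{\rm(b)} If $w$ has only frequencies $|k|\geq\delta N$, then
$$\|S(t,s)w\|_{*}\lesssim e^{-c'(t-s)/\tau}\,\frac{g(t)}{g(s)}\,\|w\|_{*}.$$
\end{lemma}

For $-3\le j\le5$, the usual commutator estimates give, for solutions of $\partial_{t}w=\cA w$,
\begin{equation}\label{Hj}
\frac{d}{dt}\|w\|_{H^{j}}^{2}+2\|w\|_{H^{j+\mu/2}}^{2}\le C\big(1+\|(\bar u,\bar\theta)\|_{C^{10}}\big)\|w\|_{H^{j}}^{2}.
\end{equation}
If $j\geq0$ and $t\in I$, interpolation bounds the right side by $\|w\|_{H^{j+\mu/2}}^{2}+N^{C}\|w\|^{2}$. Since $g$ is increasing, part (a) follows from
\begin{equation}\label{L2}
\|S(t,s)w\|\le N^{C}\frac{g(t)}{g(s)}\|w\|_{H^{1}}.
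\end{equation}
We prove \eqref{L2} and (b) in Subsections \ref{case1} and \ref{case2}.

An \emph{envelope} is a real trigonometric polynomial $E(x,y)$ with frequencies $|\xi|\le N^{\eta}$ and $\sum|\hat E|\le2$. It defines a \emph{seed} $f=(u,\theta)$ by
\begin{equation}\label{seed}
\begin{aligned}
&\curl u=N\re\big(E\,\mathsf p(Nx)e^{i\kappa Ny}\big),\quad\theta=0&&\mbox{in Case 1},\\
&u=0,\quad\theta=\re\big(E\,\mathsf p(Nx)e^{i\kappa Ny}\big)&&\mbox{in Case 2}.
\end{aligned}
\end{equation}
The first two Picard iterates are
$$w^{(1)}(t)=S(t,t_{n})f,\qquad w^{(2)}(t)=\int_{t_{n}}^{t}S(t,s)\cN(w^{(1)},w^{(1)})(s)\,ds.$$
By Lemma \ref{growth}(a),
\begin{equation}\label{iter}
\|w^{(1)}(t)\|_{H^{5}}\le N^{C}g(t),\qquad\|w^{(2)}(t)\|_{H^{4}}\le N^{C}g(t)G.
\end{equation}
Let $z$ be the part of $w^{(2)}$ with $|k|\le2N^{\eta}$. The other part has $|k|\geq\delta N$. Define
\begin{align*}
\cT H&=(\nabla^{\perp}\Delta^{-1}\partial_{x}\partial_{y}H,\,0),&Z&=\tau G^{2}&&\mbox{in Case 1},\\
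\cT H&=(0,\,\partial_{x}H),&Z&=\tau N^{-\alpha}G^{2}&&\mbox{in Case 2}.
\end{align*}

\begin{lemma}\label{imprint}
There is a real number $J$ with $N^{-\eta}Z\le|J|\lesssim Z$ such that, for every envelope $E$,
$$\|z(t_{*})-J\,\cT(E^{2})\|_{H^{-3}}\le N^{-c/3}Z.$$
\end{lemma}

We collect some notation for the proofs. Write $w^{(1)}=\re(\tilde u,\tilde\theta)$, where $(\tilde u,\tilde\theta)$ has frequencies in the strip $|k-\kappa N|\le N^{\eta}$. Then $z(t_n)=0$ and
\begin{equation}\label{zeq}
\partial_{t}z=\cA z-(\PP\nabla\cdot\sigma,\,\nabla\cdot h),\qquad
\sigma=\tfrac12\re\big(\tilde u\otimes\overline{\tilde u}\big),\quad h=\tfrac12\re\big(\tilde u\,\overline{\tilde\theta}\big).
\end{equation}
Suppose a symbol $\mathfrak m$ has Lipschitz constant $\ell$ on that strip, and $\tilde E$ has frequencies $|k|\le N^{\eta}$. For $\xi_{0}=(l_{0},\kappa N)$, Plancherel's identity gives
\begin{equation}\label{mult}
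\big\|\big(\mathfrak m(-i\nabla)-\mathfrak m(\xi_{0})\big)\big(\tilde Ee^{i\xi_{0}\cdot(x,y)}\big)\big\|\le\ell\,\|\nabla\tilde E\|.
\end{equation}
The fast variables are $X=Nx$ and $T=t/\tau$. We write $|D|=(\kappa^{2}-\partial_{X}^{2})^{1/2}$, and $\langle\cdot\rangle$ for the mean in $X$. The Hilbert space with orthonormal basis $e^{i(b+j)X}$, $j\in\ZZ$, is called $\mathcal H_{b}$.

\subsection{\textbf{Case 1}}\label{case1}

The inviscid linearization of the vorticity equation at the Kolmogorov flow $\cos X\,e_{2}$ is
$$\cL=-i\kappa\cos X\,(1-|D|^{-2}).$$
For any $b\in\mathbb R$ and $\kappa>0$, let $\lambda(b,\kappa)$ be the largest real part in the spectrum of $\cL$ on $\mathcal H_{b}$. We define $\lambda=\sup\lambda(b,\kappa)$. The next lemma is proved in the Appendix.

\begin{lemma}\label{Kol}
{\rm(i)} The operator $\cL$ is the sum of a bounded skew-adjoint operator and a compact operator of norm at most $1/\kappa$. Moreover $\lambda(b,\kappa)\le\kappa$, and $\frac14\le\lambda\le1$.

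{\rm(ii)} Suppose that $\nu>0$ is not the real part of a point of the spectrum. There is a self-adjoint $Q=\Gamma-(2\nu)^{-1}$, where the matrix $\Gamma$ has finitely many nonzero entries, such that
$$2\re\big(Q(\cL-\nu)\Omega,\Omega\big)\geq\tfrac14\|\Omega\|^{2}.$$
If $\nu>\lambda(b,\kappa)$, then $Q$ is strictly negative definite. If $\nu<\lambda(b,\kappa)$, then $(Q\Omega,\Omega)>0$ for some trigonometric polynomial $\Omega\in\mathcal H_b$.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{growth} in Case 1}]
The linearized system is
$$\partial_{t}u+\Lambda^{\alpha}u+\PP(v\partial_{y}u+u^{x}v'e_{2})=\PP(\theta e_{2}),\qquad
\partial_{t}\theta+\Lambda^{\beta}\theta+v\partial_{y}\theta+u^{x}\bar\theta'=0,$$
where a prime on $v$ or $\bar\theta$ means $\partial_x$. Write $v=v_{0}(t)\cos Nx+v^{r}$, so that $0\le Nv_{0}\le\rho$. The decreasing function
$$d(t)=N^{\eta/4}+(MN^{\alpha+\beta})^{1/2}e^{-N^{\beta}t/2}$$
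satisfies
\begin{equation}\label{d}
|\bar\theta'|\le d^{2},\qquad|\bar\theta''|\le Nd^{2},\qquad\int_{I}d\le1,\qquad N^{-\beta}\int_{I}d^{2}\lesssim N^{\alpha-\beta}.
\end{equation}

\emph{Frequencies $|k|\le\delta N$.} Let $\varpi$ be a Fourier multiplier in $x$, smooth on the scale $N$, with $1\le\varpi\le\delta^{-1/2}$. We take $\varpi=\delta^{-1/2}$ for $|l|\le N/4$ and $\varpi=1$ for $|l|\geq N/2$. The operator $v_{0}\cos Nx\,\partial_{y}$ has norm at most $\delta\rho$ on $L^2$. Where $|l|\geq N/4$ we have $|\widehat{u^{x}}|\le4\delta|\hat u|$. The frequencies $|l|\le N/4$ are moved by $\sin Nx$ to the region where $\varpi=1$. So, in the norm $\|\varpi u\|$, the two terms containing $v_{0}$ have total norm at most $C\delta^{1/2}\rho$. Fix $\delta\le\frac1{10}$ with $C\delta^{1/2}\le\lambda$.

The operator $v^{r}\partial_{y}$ is skew-adjoint, and its commutator with $\varpi$ is $O(N^{\eta/2})$. Hence $Y=d\|\varpi u\|+\|\theta\|$ satisfies
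$$\dot Y\le\big(\lambda\rho+C'd+O(N^{\eta/2})\big)Y.$$
This proves \eqref{L2} for these frequencies.

\emph{Frequencies $k\geq\delta N$.} Negative $k$ are handled by conjugation. The vorticity solves
\begin{equation}\label{vort}
\partial_{t}\omega=Nv_{0}\cL\omega-\Lambda^{\alpha}\omega-v^{r}\partial_{y}\omega-u^{x}(v^{r})''+\partial_{x}\theta,
\end{equation}
where $\cL$ has parameter $k/N$ and acts on each class of frequencies $l$ modulo $N$.

If $k\geq N/\lambda$, put $\|\omega\|_{Q}=\|\omega\|$. Otherwise apply Lemma \ref{Kol}(ii), with $\nu=\lambda+\varepsilon$, at each point of the compact parameter set $(\mathbb R/\ZZ)\times[\delta,1/\lambda]$. The inequalities there are linear in $Q$ and, with smaller constants, persist at nearby points. A smooth partition of unity therefore gives a norm $\|\omega\|_{Q}^{2}=-(Q\omega,\omega)$, uniformly equivalent to the $L^{2}$ norm, in which $\cL$ has growth rate at most $\nu$.

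The operator $Q+(2\nu)^{-1}$ is a finite sum of terms $e^{ijNx}\chi(-i\partial_{x}/N)$ with $\chi\in C_{c}^{\infty}$. Its product with $\Lambda^{\alpha}$ has norm at most $C'N^{\alpha}$. Its commutator with $v^{r}\partial_{y}$ is $O(N^{\eta/2})$. Since $\|v'\|_{L^\infty}\lesssim N^{\alpha}$ and $\alpha<\beta$, we obtain
\begin{align*}
\frac d{dt}\|\omega\|_{Q}&\le\big((\lambda+\varepsilon)\rho+C'/\tau\big)\|\omega\|_{Q}+C'\|\nabla\theta\|,\\
\frac d{dt}\|\nabla\theta\|&\le-\tfrac12(\delta N)^{\beta}\|\nabla\theta\|+C'd^{2}\|\omega\|.
\end{align*}
Multiply the second inequality by a large multiple of $N^{-\beta}$, add it to the first, and use \eqref{d}. This gives (b) for times up to $\tau\log M$, where $e^{C't/\tau}\lesssim1$.

After that time $\int\rho\le1$, and we use the plain norm $\|\omega\|$. For this norm the first inequality holds with the coefficient $\rho/\delta-\frac12(\delta N)^{\alpha}$. This proves (b), and (b) implies \eqref{L2} for these frequencies.
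\end{proof}

Next we consider the cell problem
\begin{equation}\label{cell1}
\partial_{T}\Omega=Me^{-T}\cL\Omega-|D|^{\alpha}\Omega,\qquad\Omega(0)=\mathsf p.
\end{equation}
Let $U(X,T)e^{i\kappa Y}$ be the velocity with vorticity $\Omega e^{i\kappa Y}$, where $Y=Ny$. Put $\Sigma=\frac12\re(U\otimes\overline U)$, $W=Me^{-T}\cos X$, and
$$F=\int_{0}^{\infty}\big\langle\Sigma_{yy}-\Sigma_{xx}+\partial_{X}W\,\Sigma_{xy}\big\rangle\,dT.$$
The preceding proof applies to \eqref{cell1} and gives $\|\Omega\|\lesssim e^{-c'T}g(\tau T)$. Thus $|F|\lesssim G^{2}$. Since
$$\frac d{dT}\big\||D|^{j}\Omega\big\|\lesssim\big\||D|^{j-1}\Omega\big\|\qquad(j\geq1),$$
the derivatives of $\Omega$ are also $O(g(\tau T))$ for $\tau T\le t_{*}$. Finally, $\Omega$ stays even in $X$. So $\Sigma_{xy}$ is odd and $\langle\Sigma_{xy}\rangle=0$.

\begin{lemma}\label{flux1}
One can choose $b$, $\kappa>0.24$ and $\mathsf p$ so that $F\le-N^{-\eta}G^{2}$.
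\end{lemma}

\begin{proof}
Isolated eigenvalues depend continuously on the parameters. So there are rational $b,\kappa$ with $2b\notin\ZZ$ and $\lambda(b,\kappa)>\lambda-\varepsilon$. Lemma \ref{Kol}(i) gives $\kappa>0.24$.

Apply Lemma \ref{Kol}(ii) with some $\nu\in(\lambda-2\varepsilon,\lambda-\varepsilon)$. Take a trigonometric polynomial $\mathsf p_{b}\in\mathcal H_{b}$ with $(Q\mathsf p_{b},\mathsf p_{b})>0$, and set $\mathsf p(X)=\mathsf p_{b}(X)+\mathsf p_{b}(-X)$. The spaces $\mathcal H_{b}$ and $\mathcal H_{-b}$ are orthogonal and invariant. Since $\Gamma|D|^{\alpha}$ is bounded, the component $\Omega_{b}$ of $\Omega$ satisfies
$$\frac d{dT}(Q\Omega_{b},\Omega_{b})\geq2\nu Me^{-T}(Q\Omega_{b},\Omega_{b})+\big(\tfrac14Me^{-T}-C'\big)\|\Omega_{b}\|^{2}.$$
Integrate while $Me^{-T}\geq4C'$. We have $(Q\Omega_{b},\Omega_{b})\le(\Gamma\Omega_{b},\Omega_{b})\le C'\|U\|^{2}$, and so
\begin{equation}\label{Ulow}
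\int_{0}^{\infty}\|U\|^{2}\,dT\geq c'e^{2(\lambda-2\varepsilon)M}=c'N^{-3\eta/5}G^{2}.
\end{equation}

The energy identity for \eqref{cell1} is
$$\frac12\frac d{dT}\|U\|^{2}+\big\||D|^{\alpha/2}U\big\|^{2}=-2\langle\partial_{X}W\,\Sigma_{xy}\rangle.$$
Let $\hat U_{l}$ be the Fourier coefficients of $U$, and $r^{2}=l^{2}+\kappa^{2}$. Then
$$\langle\Sigma_{yy}-\Sigma_{xx}\rangle=\frac12\sum_l\Big(1-\frac{2\kappa^{2}}{r^{2}}\Big)|\hat U_{l}|^{2}.$$
Therefore
$$F=\frac14\|U(0)\|^{2}-\frac12\int_{0}^{\infty}\sum_{l}\Big(r^{\alpha}-1+\frac{2\kappa^{2}}{r^{2}}\Big)|\hat U_{l}|^{2}\,dT.$$
The factor in parentheses has a positive lower bound. This is clear for $r\geq1$. For $r\le1$ we use $\alpha<\frac12$, which holds in Case 1:
$$r^{2}(1-r^{\alpha})\le r^{2}(1-r^{1/2})<0.09<2\kappa^{2}.$$
The lemma now follows from \eqref{Ulow}.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{imprint} in Case 1}]
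All times in this proof lie in $[t_{n},t_{*}]$.

\emph{Step 1: the first iterate.} Let
$$\tilde E=E\exp\Big(-i\kappa N\int_{t_{n}}^{t}v^{r}(x,t')\,dt'\Big),\qquad\mbox{so that}\quad\|\nabla\tilde E\|_{L^\infty}\lesssim N^{1-\alpha+\eta}.$$
We compare $(\tilde u,\tilde\theta)$ with the state whose vorticity is $N\tilde E\,\Omega(Nx,t/\tau)e^{i\kappa Ny}$ and whose temperature is zero. At time $t_{n}\le N^{-10}$ they differ by $O(t_{n}/\tau)$ in $\|\cdot\|_{*}$.

Insert this state in \eqref{vort}. The phase of $\tilde E$ cancels the large part of $v^{r}\partial_{y}\omega$. Apply \eqref{mult} to the symbols $|\xi|^{\alpha}$ and $\xi/|\xi|^{2}$, and sum over the Fourier modes of $\Omega$. The residual, measured in $\|\cdot\|_{*}$, is
$$O\big((N^{2\eta}+N^{\alpha}e^{-N^{\beta}t})g(t)\big).$$
The second term comes from $\rho-Nv_{0}$. The residual in the temperature equation is $O(N^{-\beta}d^{2}g)$.

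Duhamel's formula, Lemma \ref{growth}(b) and \eqref{d} bound the error by
$$O\big((N^{2\eta-\alpha}+N^{\alpha-\beta})g\big).$$
Using \eqref{mult} once more, we find
$$\big\|\tilde u-\tilde E\,U(Nx,t/\tau)e^{i\kappa Ny}\big\|\lesssim N^{-c}g(t).$$
Because $g(t)\le e^{N^{\beta}t/2}$, the temperature equation gives
$$\|\tilde\theta\|\le\int d^{2}\|\tilde u\|\,dt\lesssim N^{\alpha}+N^{\eta-\alpha}G\lesssim N^{\eta-\alpha}G.$$
Since $|\tilde E|^2=E^2$, it follows that
\begin{equation}\label{sig1}
\|\sigma-E^{2}\Sigma(Nx,t/\tau)\|_{L^{1}}\lesssim N^{-c}G^{2},\qquad\|h\|_{L^{1}}\lesssim N^{\eta-\alpha}G^{2}.
\end{equation}

\emph{Step 2: bounds for $z$.} Write $z=(u,\theta)$, $\varphi=\widehat{\curl u}/|\xi|^{2}$, $\psi=\hat\theta/|\xi|$ and $\mathbf e=(N,0)$. Recall that $|k|\le2N^{\eta}$. Equation \eqref{zeq} reads
\begin{align}
(\partial_{t}+|\xi|^{\alpha})\varphi&=\frac{(l^{2}-k^{2})\hat\sigma_{xy}+lk(\hat\sigma_{yy}-\hat\sigma_{xx})}{|\xi|^{2}}\notag\\
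&\quad-\frac{ikv_{0}}2\sum_{\pm}\Big(1\pm\frac{2Nl}{|\xi|^{2}}\Big)\varphi(\xi\pm\mathbf e)+R_{1},\label{phi}\\
(\partial_{t}+|\xi|^{\beta})\psi&=-\frac{ikv_{0}}2\sum_{\pm}\frac{|\xi\pm\mathbf e|}{|\xi|}\psi(\xi\pm\mathbf e)+R_{2}+R_{3}.\notag
\end{align}
The terms $R_{1},R_{2}$ collect $\partial_{x}\theta$ and all terms with $v^{r},\theta^{r}$. By \eqref{rest} they are $O\big(N^{2\eta}\sup_{\xi}(|\varphi|+|\psi|)\big)$. The term $R_{3}$ comes from $h$ and from layer $n$ of $\bar\theta$. By \eqref{sig1}, \eqref{iter} and $g(t)\le e^{N^{\beta}t/2}$,
$$\int|R_{3}|\,dt\lesssim N^{\eta-\alpha}Z+N^{C}G\lesssim N^{\eta-\alpha}Z.$$

We use the supremum over $\xi$ and $t$, with weight $N^{-\eta}$ where $|l|<N/2$ and weight $1$ elsewhere. Note that $\int v_{0}\,dt\lesssim N^{-1}$. Where $|l|\geq N/2$, the sums over $\pm$ have coefficients $O(N^{\eta}v_{0})$. Where $|l|<N/2$, they have coefficients $O(Nv_{0})$, but involve only frequencies of weight $1$. After integration in time these sums thus have norm $O(N^{-\eta})$, and $R_{1},R_{2}$ have norm $O(N^{3\eta-\alpha})$. Absorbing them, we get
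\begin{equation}\label{zb}
|\varphi|\lesssim Z\ \ \mbox{for }|l|\geq N/2,\qquad|\varphi|\lesssim N^{\eta}Z,\qquad|\psi|\lesssim N^{-c}Z.
\end{equation}

\emph{Step 3: the imprint.} Let $|\xi|\le N^{c/2}$. The function $\Sigma$ is periodic in $X$ with a fixed period, and $E^{2}$ has frequencies at most $2N^{\eta}$. By \eqref{sig1}, up to errors $O(N^{-c}G^{2})$,
$$\hat\sigma(\xi)=\widehat{E^{2}}(\xi)\langle\Sigma\rangle,\qquad\hat\sigma(\xi\pm\mathbf e)=\widehat{E^{2}}(\xi)\langle\Sigma e^{\mp iX}\rangle.$$
Use \eqref{phi} at $\xi\pm\mathbf e$, with the bounds \eqref{zb}. This gives
$$\varphi(\xi\pm\mathbf e,\tau T)=\tau\widehat{E^{2}}(\xi)\int_{0}^{T}e^{-(T-T')}\langle\Sigma_{xy}e^{\mp iX}\rangle(T')\,dT'+O(N^{-c}Z).$$
Now use \eqref{phi} at $\xi$. The damping, $R_{1}$ and the summand $1$ in the parentheses contribute $O(N^{-c}Z)$. So does the replacement of $Nv_{0}$ by $\rho$. Since $\int_{T'}^{\infty}e^{-T}e^{-(T-T')}dT=\frac12e^{-T'}$, the rest of the sum over $\pm$ contributes
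$$-\frac{lk}{|\xi|^{2}}\,\tau\widehat{E^{2}}(\xi)\int_{0}^{\infty}Me^{-T}\langle\Sigma_{xy}\sin X\rangle\,dT+O(N^{-c}Z).$$
Add the contribution of $\hat\sigma(\xi)$, and recall that $\langle\Sigma_{xy}\rangle=0$. We obtain
$$\varphi(\xi,t_{*})=\tau F\,\frac{lk}{|\xi|^{2}}\,\widehat{E^{2}}(\xi)+O(N^{-c}Z).$$
By \eqref{zb}, the temperature and the frequencies $|\xi|>N^{c/2}$ contribute $O(N^{\eta-c/2}Z)$ to the $H^{-3}$ norm. The lemma follows with $J=-\tau F$.
\end{proof}

\subsection{\textbf{Case 2}}\label{case2}

Write $\zeta=u^{x}$ for the vertical velocity, $R=k^{2}/|\xi|^{2}$, and
$$a=-\partial_{x}\bar\theta=\Theta_{n}N^{\alpha+\beta}e^{-t/\tau}\cos Nx-\partial_{x}\theta^{r}.$$
The modes with $k=0$ decay freely. For $k\ne0$ we have $|\hat u|=R^{-1/2}|\hat\zeta|$, and the linearized system is
\begin{equation}\label{RT}
\partial_{t}\theta+\Lambda^{\beta}\theta=a\zeta,\qquad\partial_{t}\zeta+\Lambda^{\alpha}\zeta=R\theta.
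\end{equation}
Put $\cK_{0}=\kappa^{2}|D|^{-2-\alpha}$ if $\alpha>\beta$, and $\cK_{0}=\kappa^{2}|D|^{-2}$ if $\alpha=\beta$. On $\mathcal H_{b}$ the operator
$$\mathcal J=\cK_{0}^{1/2}\cos X\,\cK_{0}^{1/2}$$
is a symmetric tridiagonal matrix, with zero diagonal and positive entries next to it. Let $\lambda$ be the supremum of its norm over all $b$ and $\kappa>0$.

Of two neighbouring values of $|D|$, both are at least $\kappa$ and one is at least $\frac12$. Hence $\lambda<\infty$. If $\alpha=\beta$, then $\|\mathcal J\|\le1$, and letting $\kappa\to\infty$ shows that $\lambda=1$. In Case 2 we take $\delta=\kappa/2$.

\begin{proof}[\textbf{Proof of Lemma \ref{growth} in Case 2}]
Fix $k\neq0$. First let $\alpha>\beta$. Put
$$\cK=R\Lambda^{-\alpha}\le|k|^{-\alpha},\qquad\chi=\zeta-\cK\theta,\qquad Y^{2}=(\theta,\cK\theta)+(\chi,\cK^{-1}\chi).$$
Then $Y$ is comparable to $\|\cK^{1/2}\theta\|+\|\Lambda^{\alpha/2}u\|$, and $\partial_{t}\chi=-\Lambda^{\alpha}\chi-\cK\partial_{t}\theta$. Consequently
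\begin{align*}
Y\dot Y&=\re(\cK\theta-\chi,\partial_{t}\theta)-(\chi,\cK^{-1}\Lambda^{\alpha}\chi)\\
&=(a\cK\theta,\cK\theta)-(a\chi,\chi)-\re(\cK\theta-\chi,\Lambda^{\beta}\theta)-(\chi,\cK^{-1}\Lambda^{\alpha}\chi)\\
&\le\big(\|\cK^{1/2}a\cK^{1/2}\|-\tfrac12|k|^{\beta}\big)Y^{2}.
\end{align*}
The last step uses the Cauchy--Schwarz inequality and $\Lambda^{\beta}\le\Lambda^{\alpha}$. By scaling and \eqref{rest}, $\|\cK^{1/2}a\cK^{1/2}\|\le\lambda\rho+N^{\eta/2}$. This controls $u$. For $\theta$ we use
$$\frac d{dt}\|\theta\|\le-|k|^{\beta}\|\theta\|+\|a\|_{L^\infty}\|u\|,\qquad\int_{I}\|a\|_{L^\infty}\lesssim N^{\alpha}.$$
Both \eqref{L2} and (b) follow.

Now let $\alpha=\beta$, so that $|a|\le\rho^{2}+N^{\eta/2}$. Let $d(t)$ be decreasing with $d^{2}\geq|a|$. Then $Y^{2}=\|\theta\|^{2}+d^{2}\|u\|^{2}$ satisfies $\dot Y\le(d-|k|^{\alpha})Y$. Take $d=\rho+N^{\eta/4}$ to get \eqref{L2}, and $d=\rho+\frac12(\delta N)^{\alpha}$ to get (b).
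\end{proof}

The cell problem is now
\begin{equation}\label{cell2}
\begin{aligned}
&\partial_{T}\vartheta+|D|^{\beta}\vartheta=\Theta_{n}e^{-T}\cos X\;V,&&\vartheta(0)=\mathsf p,\\
&N^{\beta-\alpha}\partial_{T}V+|D|^{\alpha}V=\kappa^{2}|D|^{-2}\vartheta,&&V(0)=0,
\end{aligned}
\end{equation}
and we set $F=\frac12\int_{0}^{\infty}\langle V\vartheta\rangle\,dT$. The preceding proof applies to \eqref{cell2} and gives $\|\vartheta\|+\|V\|\lesssim e^{-c'T}g(\tau T)$. Thus $|F|\lesssim G^{2}$. The second equation gains two derivatives. By induction, the $X$-derivatives of $\vartheta$ and $V$ are $O(g(\tau T))$ for $\tau T\le t_{*}$.

\begin{lemma}\label{flux2}
One can choose $b$, $\kappa$ and a real $\mathsf p$ so that $F\geq N^{-\eta}G^{2}$.
\end{lemma}

\begin{proof}
By the Perron--Frobenius theorem and continuity, there are rational $b,\kappa$ with $2b\notin\ZZ$ for which a finite section of $\mathcal J$ has an eigenvalue larger than $\lambda-\varepsilon$, with a positive eigenvector $e$. Let $\mathsf p_{b}=\cK_{0}^{-1/2}e$ and $\mathsf p(X)=\mathsf p_{b}(X)+\mathsf p_{b}(-X)$. Then $\mathsf p$, $\vartheta$ and $V$ are real.

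Written for Fourier coefficients, \eqref{cell2} has nonnegative off-diagonal terms. So all coefficients stay nonnegative, and the comparison principle holds. Put $r(T)=\tau\rho(\tau T)$. Let $\varsigma=1-\varepsilon/\lambda$ if $\alpha>\beta$, and $\varsigma=1/r$ if $\alpha=\beta$. We claim that
$$\vartheta=\phi\,\cK_{0}^{-1/2}e,\qquad V=\phi\,\varsigma\,\cK_{0}^{1/2}e,\qquad\dot\phi/\phi=(\lambda-2\varepsilon)r-C',$$
is a subsolution when $C'$ is large.

Outside the finite section there is nothing to check. On the section, the first equation requires
$$\dot\phi/\phi+|D|^{\beta}\le(\lambda-\varepsilon)\,\varsigma\,\Theta_{n}e^{-T}.$$
This holds because $\Theta_{n}e^{-T}$ equals $r$ if $\alpha>\beta$, and equals $r^{2}$ if $\alpha=\beta$. If $\alpha>\beta$, the second equation requires $N^{\beta-\alpha}\varsigma\dot\phi/\phi\le(\varepsilon/\lambda)|D|^{\alpha}$, which is true for large $N$. If $\alpha=\beta$, it requires $\dot\phi/\phi+\frac12+|D|^{\alpha}\le r$, which is true because $\lambda=1$.

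By positivity and Duhamel's formula, the solution at $T=1/M$ dominates this subsolution with $\phi(1/M)=c'/M$. For $2\log M\le T\le2\log M+1$ we then have $\varsigma\geq c'$ and $\phi\geq M^{-C'}e^{(\lambda-2\varepsilon)M}$. Since $\langle V\vartheta\rangle$ is a sum of products of nonnegative coefficients,
$$F\geq M^{-C'}N^{-3\eta/5}G^{2}\geq N^{-\eta}G^{2}.\qedhere$$
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{imprint} in Case 2}]
Again all times lie in $[t_{n},t_{*}]$. Insert
$$\theta=E\,\vartheta(Nx,t/\tau)e^{i\kappa Ny},\qquad\zeta=N^{-\alpha}E\,V(Nx,t/\tau)e^{i\kappa Ny}$$
in \eqref{RT}. Use \eqref{mult}, \eqref{rest} and the fact that $E$ has frequencies at most $N^\eta$. The residual is $O\big((N^{\alpha-1+\eta}+N^{\eta-\alpha})g\big)$ in $\|\cdot\|_{*}$. The initial error is $O(N^{-9})$. By Lemma \ref{growth}(b), this state differs from $(\tilde u,\tilde\theta)$ by $O(N^{-c}g)$ in $\|\cdot\|_{*}$.

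Incompressibility gives
$$\tilde u^{y}=iN^{-\alpha}\kappa^{-1}E\,\partial_{X}V\,e^{i\kappa Ny}+O(N^{-\alpha-c}g)\quad\mbox{in }L^2.$$
The functions $E$, $V$ and $\vartheta$ are real. So the leading terms of $h^{y}$ and $\sigma_{xy}$ vanish. Since $N^{-2\alpha}G^{2}\le Z$, we have in $L^{1}$
\begin{equation}\label{sig2}
\begin{gathered}
h=\tfrac12N^{-\alpha}E^{2}\,V\vartheta\,e_{2}+O(N^{-c}Z/\tau),\\
\sigma=O(Z),\qquad\sigma_{xy}=O(N^{-c}Z).
\end{gathered}
\end{equation}

Write $z=(u,\theta)$, $\zeta=u^{x}$, and $Y=\sup_{\xi,t}|\hat\theta|/|\xi|$. In \eqref{zeq}, the right side of the equation for $\hat\zeta$ is at most
$$\frac{k^{2}}{|\xi|}\big(Y+2|\hat\sigma|\big)+|k||\hat\sigma_{xy}|.$$
Hence $|\hat\zeta|\lesssim\tau N^{\eta}(Y+Z)$ for all $\xi$. For $|l|\geq N/2$, the damping gives the better bound
$$|\hat\zeta|\lesssim N^{-\alpha+\eta-c}(Y+Z).$$

The amplitude of layer $n$ of $a$ has time integral $O(N^{\alpha})$, and this layer shifts $l$ by $\pm N$. To estimate $a\zeta$ at a frequency with $|l|<N/2$, use the second bound on $\hat\zeta$. At a frequency with $|l|\geq N/2$, use the first bound and $|\xi|\geq N/2$. For the term with $\theta^{r}$, use the first bound and \eqref{rest}. In each case $a\zeta$ contributes $O(N^{\eta-c}(Y+Z))$ to $|\hat\theta|/|\xi|$.

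The term $\nabla\cdot h$ contributes $O(Z)$, so $Y\lesssim Z$. The velocity equation then gives $|\hat u|\lesssim\tau|\xi|Z$. For $|\xi|\le N^{c/2}$, the damping of $\hat\theta$ contributes $O(N^{-c}|\xi|Z)$, and \eqref{sig2} yields
$$\hat\theta(\xi,t_{*})=-il\,\tau N^{-\alpha}F\,\widehat{E^{2}}(\xi)+O(N^{\eta-c}|\xi|Z).$$
The other frequencies contribute $O(N^{-c/2}Z)$ to the $H^{-3}$ norm. The lemma follows with $J=-\tau N^{-\alpha}F$.
\end{proof}

\subsection{\textbf{Both cases}}

It remains to follow the imprint to the end of $I$, and to estimate the nonlinear remainder.

\begin{lemma}\label{end}
At time $t_{n-1}$, the iterate $w^{(1)}$ is negligible in $H^{3}$, and
$$\|w^{(2)}(t_{n-1})-J\cT(E^{2})\|_{H^{3}}\lesssim|J|\big(N^{-c/5}+N^{-\eta/2}\|\cT(E^{2})\|_{H^{4}}\big).$$
\end{lemma}

\begin{proof}
By Lemma \ref{growth}(b), \eqref{iter} and interpolation, $w^{(1)}$ is negligible in $H^{4}$ for $t\geq t_{*}$. So the source of $w^{(2)}$ is negligible after $t_{*}$. In the same way, $w^{(2)}-z$ is negligible in $H^{3}$ at time $t_{n-1}$.

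On $[t_{*},t_{n-1}]$ the coefficient on the right of \eqref{Hj} is $O(N^{\eta/2})$, so its time integral is $O(N^{-\eta/2})$. Divide this interval into $\lceil12/\mu\rceil$ equal parts. By \eqref{Hj}, each part gains $\mu/2$ derivatives at the cost $O(N^{\eta/2})$. Thus $S=S(t_{n-1},t_{*})$ satisfies
$$\|Sw\|_{H^{3}}\lesssim N^{7\eta/\mu}\|w\|_{H^{-3}},\qquad\|Sw-w\|_{H^{3}}\lesssim N^{-\eta/2}\|w\|_{H^{4}}.$$
Apply the first estimate to the error in Lemma \ref{imprint}, and the second to $J\cT(E^{2})$. The claim follows because $7\eta/\mu=0.07c$ and $Z\le N^{\eta}|J|$.
\end{proof}

\begin{lemma}\label{nonlin}
Let $s>0$ and $A=sG\le N^{1-P}$. Let $w(t_{n})$ be smooth, with $\|w(t_{n})-sf\|_{H^{3}}\le sN^{-3P}$. Then \eqref{pert} has a smooth solution on $I$, and there
$$\|w\|_{H^{3}}\le N^{C}A,\qquad\|w-sw^{(1)}-s^{2}w^{(2)}\|_{H^{3}}\le N^{C}A\,(A^{2}+N^{-3P}).$$
\end{lemma}

\begin{proof}
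Put $w^{a}=sw^{(1)}+s^{2}w^{(2)}$ and $r=w-w^{a}$. By \eqref{iter}, $\|w^{a}\|_{H^{4}}\le N^{C}A$, and
$$\partial_{t}r=\cA r+\cN(w,r)+\cN(r,w^{a})+\Phi,\qquad\|\Phi(t)\|_{H^{3}}\le N^{C}sA^{2}g(t).$$
We argue while $\|r\|_{H^{3}}\le A$. Let $Y(t)=\sup_{t'\le t}\|r(t')\|_{H^{3}}/g(t')$. Duhamel's formula and Lemma \ref{growth}(a) give
$$\|r(t)\|_{H^{2}}\le N^{C}g(t)\big(sN^{-3P}+sA^{2}+AY(t)\big).$$
In the $H^{3}$ energy estimate the transport term $\cN(w,r)$ loses no derivative. With the interpolation used after \eqref{Hj}, that estimate gives
$$\|r(t)\|_{H^{3}}\le N^{C}\Big(\|r(t_{n})\|_{H^{3}}+\sup_{t'\le t}\big(\|r(t')\|+\|\Phi(t')\|_{H^{3}}\big)\Big).$$
So $Y\le N^{C}(sN^{-3P}+sA^{2}+AY)$, and the last term can be absorbed. This improves the bound $\|r\|_{H^{3}}\le A$ and proves both estimates. Local well-posedness in $H^{3}$ continues the solution through $I$.
\end{proof}

\vskip .3in
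\section{The proof of Theorem \ref{Th1}}

We restore the index $n$ on $G$, $J$, $E$ and $f$. The numbers $J_{n}$ do not depend on the envelopes.

\begin{proof}[\textbf{Proof of Theorem \ref{Th1}}]
\emph{Step 1: envelopes.} Let $E_{1}=1$. Suppose that $E_{n-1}$, and hence $f_{n-1}$, has been chosen. Since $b\notin\ZZ$, both $|l|$ and $|k|$ are comparable to $N_{n-1}$ on the spectrum of $f_{n-1}$. By \eqref{seed}, there is a real trigonometric polynomial $H_{n}$ with the same spectrum such that
$$\cT H_{n}=f_{n-1},\qquad\sum|\hat H_{n}|\le C'N_{n-1}^{-1}.$$
Let $E_{n}$ be the Taylor polynomial of degree $10P$ of $\sqrt{1+X}$, evaluated at $X=(\operatorname{sgn}J_{n})H_{n}$. Its frequencies are at most $C'N_{n-1}\le N_{n}^{\eta}$. So it is an envelope for layer $n$, and
\begin{equation}\label{match}
\|\cT(E_{n}^{2})-(\operatorname{sgn}J_{n})f_{n-1}\|_{H^{4}}\le N_{n-1}^{-9P},\qquad\|f_{n-1}\|_{H^{4}}\le N_{n-1}^{5}.
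\end{equation}

\emph{Step 2: amplitudes.} Define $s_{n}>0$ and $A_{n}=s_{n}G_{n}$ by
$$A_{1}=N_{1}^{-P},\qquad s_{n}^{2}|J_{n}|=s_{n-1}.$$
Lemma \ref{imprint} gives $1\le G_{n}^{2}/|J_{n}|\le N_{n}^{2}$. Hence
\begin{equation}\label{amp}
s_{n-1}\le A_{n}^{2}\le N_{n}^{2}s_{n-1}.
\end{equation}
We also have $s_{n-1}=A_{n-1}/G_{n-1}$ and $N_{n}^{2P}\le G_{n-1}\le N_{n}^{2P+1}$. Since $q\geq P+1$, induction gives
\begin{equation}\label{An}
N_{n}^{-P-1}\le A_{n}\le N_{n}^{-P+1}.
\end{equation}

\emph{Step 3: from one layer to the next.} Suppose that $n\geq2$ and
\begin{equation}\label{ind}
\|w(t_{n})-s_{n}f_{n}\|_{H^{3}}\le s_{n}N_{n}^{-3P}.
\end{equation}
Lemma \ref{nonlin} applies on $[t_{n},t_{n-1}]$. By \eqref{amp} and \eqref{An}, its remainder is at most
$$2N_{n}^{C}A_{n}^{3}\le2N_{n}^{C+3-P}s_{n-1}\le N_{n}^{-1}s_{n-1}.$$
Lemma \ref{end} and \eqref{match} now give
$$\|w(t_{n-1})-s_{n-1}f_{n-1}\|_{H^{3}}\lesssim s_{n-1}\big(N_{n}^{-1}+N_{n}^{-c/5}+N_{n}^{-\eta/2}N_{n-1}^{5}+N_{n-1}^{-9P}\big).$$
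We have $N_{n}^{-\eta/2}\le N_{n-1}^{-5P}$. So, for $N_{1}$ large, \eqref{ind} holds with $n-1$ in place of $n$.

\emph{Step 4: the limit.} For each $j$, let $w_{j}$ solve \eqref{pert} with $w_{j}(t_{j})=s_{j}f_{j}$. By Step 3, it satisfies \eqref{ind} for all $n\le j$. By Lemma \ref{nonlin} and \eqref{An}, it exists on $[t_{j},t_{0}]$, and
\begin{equation}\label{unif}
\|w_{j}(t)\|_{H^{3}}\le N_{n}^{-P/2}\qquad\mbox{for }t_{n}\le t\le t_{n-1},\ \ 1\le n\le j.
\end{equation}
The equation bounds $\partial_{t}w_{j}$ in $H^{2}$ on compact subsets of $(0,t_{0}]$. A subsequence therefore converges in $C_{\rm loc}((0,t_{0}];H^{2})$ to a solution $w$ of \eqref{pert}. The limit satisfies \eqref{ind} and \eqref{unif} for every $n$. In particular $w(t)\to0$ in $H^{3}$ as $t\to0$.

Thus $(\bar u,\bar\theta)+w$ solves \eqref{Bouss} with $u_{0}=0$ and $\theta_{0}=\bar\theta(0)$. Since $H^{3}\subset C^{1}$, it lies in $X^{\gamma}$ for all $\gamma<1-\alpha-\beta$. It is Lipschitz in space for $t>0$. The Sobolev energy estimates of all orders, together with the dissipation, then show that it is smooth for $t>0$. It is continuous in $L^{2}$ at $t=0$, so the energy equalities hold.

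At time $t_{0}$ the solution has zero mean and is small in $H^{3}$. The energy estimate for $\|u\|_{H^{3}}^{2}+2\|\theta\|_{H^{3}}^{2}$ continues it as a small smooth solution for all later times.

\emph{Step 5: non-uniqueness.} The seed $f_{1}$ has only the frequencies $k=\pm\kappa N_{1}$, and $\|f_{1}\|\geq c'$. By \eqref{ind} with $n=1$, the solution depends on $y$ at time $t_{1}$. Its initial data do not. Its translates in $y$ therefore form an uncountable family of distinct solutions with the same data.

Finally, \eqref{base1} and \eqref{base2} show that $\|\theta_{0}\|_{C^{\gamma}}\to0$ as $N_{1}\to\infty$, for each $\gamma<1-\alpha-\beta$.
\end{proof}

The two sequences of smooth data mentioned in the Introduction are $(\bar u,\bar\theta)(t_{j})$ and $(\bar u,\bar\theta)(t_{j})+s_{j}f_{j}$.

\vskip .3in
\section{The proof of Theorem \ref{Th2}}

\begin{proof}[\textbf{Proof of Theorem \ref{Th2}}]
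Let $(u^{1},\theta^{1})$ and $(u^{2},\theta^{2})$ be the two solutions. Their difference $(u,\theta)$ has zero mean and zero initial data, and it satisfies
\begin{align*}
\partial_{t}u+u^{1}\cdot\nabla u+\Lambda^{\alpha}u+\nabla p&=\theta e_{2}-u\cdot\nabla u^{2},\\
\partial_{t}\theta+u^{1}\cdot\nabla\theta+\Lambda^{\beta}\theta&=-u\cdot\nabla\theta^{2}.
\end{align*}
Put $r=\gamma+m<1$. Take $s>0$ with $2s<\min\{\alpha,\ \alpha+\beta+\gamma-1\}$, and let $s'=2s-\alpha$. With the Littlewood--Paley blocks $\Delta_{j}$, $j\geq0$, define
$$a_{j}=\|\Delta_{j}u\|_{L^{1}(0,T;L^{2})},\qquad b_{j}=\|\Delta_{j}\theta\|_{L^{1}(0,T;L^{2})},$$
and let $A=\sup_j2^{js}a_{j}$ and $B=\sup_j2^{js'}b_{j}$. Both are finite.

We use Bony's decomposition \cite[Chapter 2]{BCD}, with remainders written in divergence form. Since $-r<s'<1$ and $s>0$, the following bounds hold in $L^{1}(0,T;L^{2})$:
\begin{align*}
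\|\Delta_{j}(u^{1}\cdot\nabla u)-S_{j-1}u^{1}\cdot\nabla\Delta_{j}u\|+\|\Delta_{j}(u\cdot\nabla u^{2})\|&\le K2^{j(1-r)}A,\\
\|\Delta_{j}(u^{1}\cdot\nabla\theta)-S_{j-1}u^{1}\cdot\nabla\Delta_{j}\theta\|&\le K2^{j(1-r-s')}B,\\
\|\Delta_{j}(u\cdot\nabla\theta^{2})\|&\le K2^{j(1-\gamma)}A.
\end{align*}
Here $K$ depends on the exponents and on the $X^{\gamma}$ norms of the two solutions. The $L^{2}$ estimate for each block then gives
\begin{align*}
2^{js}a_{j}&\le K\min\{T,2^{-j\alpha}\}\big(2^{j(\alpha-s)}B+2^{j(1-r+s)}A\big),\\
2^{js'}b_{j}&\le K\min\{T,2^{-j\beta}\}\big(2^{j(1-r)}B+2^{j(1-\gamma-\alpha+2s)}A\big).
\end{align*}
The exponents in the first parentheses are smaller than $\alpha$. Those in the second are smaller than $\beta$. Hence $A+B\le KT^{\epsilon}(A+B)$ for some $\epsilon>0$ and all $T\le1$. So $A=B=0$ for small $T$. Repeating the argument on consecutive intervals proves the theorem.
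\end{proof}

\vskip .3in
\appendix
\section{The proof of Lemma \ref{Kol}}

(i) The operator $-i\kappa\cos X$ is bounded and skew-adjoint. The operator $i\kappa\cos X\,|D|^{-2}$ is compact, with norm at most $1/\kappa$. So the spectrum of $\cL$ off the imaginary axis consists of isolated eigenvalues of finite multiplicity, and $\lambda(b,\kappa)\le1/\kappa$.

The bound $\lambda(b,\kappa)\le\kappa$ is Howard's semicircle theorem \cite{Howard}, whose proof we recall. Let $-i\kappa\mathsf c$ be an eigenvalue with $\operatorname{Im}\mathsf c>0$, and let $\Psi$ be the stream function of an eigenfunction. Then $\phi=\Psi/(\cos X-\mathsf c)$ satisfies
$$\big((\cos X-\mathsf c)^{2}\phi'\big)'=\kappa^{2}(\cos X-\mathsf c)^{2}\phi.$$
Testing with $\overline\phi$ gives
$$\big\langle(\cos X-\mathsf c)^{2}(|\phi'|^{2}+\kappa^{2}|\phi|^{2})\big\rangle=0.$$
The imaginary and real parts of this identity show that $|\mathsf c|^{2}$ is a weighted average of $\cos^{2}X$. Thus $|\mathsf c|\le1$, which gives $\lambda(b,\kappa)\le\kappa$ and $\lambda\le1$.

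For the lower bound we follow Meshalkin and Sinai \cite{MS}. Take $b=0$, $\kappa=\frac35$, and put $m_{j}=1-(j^{2}+\kappa^{2})^{-1}$. Write $m_{j}\hat\Omega_{j}=(-i)^{j}p_{j}$. The equation $\cL\Omega=\nu\Omega$ becomes
$$a_{j}p_{j}=p_{j-1}-p_{j+1},\qquad a_{j}=\frac{2\nu}{\kappa m_{j}}.$$
For $\nu>0$ we have $a_{j}>0$ when $j\ne0$. There is an exponentially decaying solution with $p_{-j}=(-1)^{j}p_{j}$ provided that
$$-\frac{a_{0}}2=\cfrac1{a_{1}+\cfrac1{a_{2}+\cdots}}\,.$$
At $\nu=\frac14$ we have $-\frac{a_{0}}2=\frac{15}{64}$, $a_{1}=\frac{85}{27}$ and $a_{2}>1$. So the right side exceeds $\frac{27}{112}>\frac{15}{64}$. For large $\nu$ the left side is the larger one. By continuity there is an eigenvalue $\nu>\frac14$.

(ii) Let $\Pi$ be the spectral projection of $\cL$ for the half-plane of real parts larger than $\nu$. It has finite rank. Define a bounded self-adjoint operator $Q_{0}$ by
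$$(Q_{0}\Omega,\Omega)=\int_{-\infty}^{0}\|e^{s(\cL-\nu)}\Pi\Omega\|^{2}\,ds-\int_{0}^{\infty}\|e^{s(\cL-\nu)}(1-\Pi)\Omega\|^{2}\,ds.$$
The corresponding operator integrals converge in norm. Differentiating along $e^{s(\cL-\nu)}$ gives
$$2\re\big(Q_{0}(\cL-\nu)\Omega,\Omega\big)=\|\Pi\Omega\|^{2}+\|(1-\Pi)\Omega\|^{2}\geq\tfrac12\|\Omega\|^{2}.$$
If $\Pi=0$, then $Q_{0}$ is strictly negative definite, because $\cL$ is bounded. If $\Pi\ne0$, then $Q_{0}$ is positive on the range of $\Pi$.

By Duhamel's formula, $e^{s\cL}$ differs from a unitary operator by a compact one. Hence $Q_{0}+(2\nu)^{-1}$ is compact. Approximate it in norm by a self-adjoint matrix $\Gamma$ with finitely many nonzero entries. Since $\cL$ is bounded and trigonometric polynomials are dense, $Q=\Gamma-(2\nu)^{-1}$ has all the stated properties. \qed

\vskip .3in
\end{document}
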